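\documentclass{amsart}

\usepackage{amssymb,amsmath,amsthm}
\usepackage{hyperref}

\newtheorem{lem}{Lemma}[section]
\newtheorem{definition}[lem]{Definition}
\newtheorem{cor}[lem]{Corollary}
\newtheorem{theorem}[lem]{Theorem}
\newtheorem{prop}[lem]{Proposition}
\newtheorem{conj}[lem]{Conjecture}

\newcommand{\GL}{\mathrm{GL}}
\newcommand{\la}{\mathrm{la}}
\newcommand{\ad}{\mathrm{ad}}
\newcommand{\Ad}{\operatorname{Ad}}
\newcommand{\Ind}{\operatorname{Ind}}
\newcommand{\Ch}{\operatorname{Ch}}
\newcommand{\gr}{\operatorname{gr}}
\newcommand{\pr}{\operatorname{pr}}
\newcommand{\FF}{{\mathbb F}}
\newcommand{\QQ}{{\mathbb Q}}
\newcommand{\ZZ}{{\mathbb Z}}
\newcommand{\cL}{{\mathcal L}}
\newcommand{\cM}{{\mathcal M}}
\newcommand{\fa}{\mathfrak{a}}
\newcommand{\fb}{\mathfrak{b}}
\newcommand{\fg}{\mathfrak{g}}
\newcommand{\fh}{\mathfrak{h}}
\newcommand{\fq}{\mathfrak{q}}
\newcommand{\bG}{\mathbf{G}}
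\newcommand{\bH}{\mathbf{H}}
\newcommand{\va}{\mathbf{a}}
\newcommand{\vb}{\mathbf{b}}
\newcommand{\vm}{\mathbf{m}}
\newcommand{\oN}{\overline{N}}
\newcommand{\oM}{\overline{M}}

\title[Simple Iwasawa modules without infinitesimal character]{Simple Iwasawa modules without infinitesimal character for all non-abelian $p$-adic reductive groups}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Dospinescu and Schraen conjectured that the locally analytic vectors of an absolutely irreducible admissible Banach representation have finite length and an infinitesimal character. Fu disproved this for the quaternion algebra over $\QQ_p$ and asked about quasi-split groups. We show that both assertions fail for every connected reductive group other than a torus, over every $p$-adic field. For quasi-split groups of semisimple rank one, including $\GL_2(\QQ_p)$, our counterexamples have the largest possible canonical dimension.
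\end{abstract}
\maketitle
\tableofcontents

\section{Introduction}\label{intro}
An irreducible unitary representation of a real reductive group has an infinitesimal character: the center of the enveloping algebra acts on its smooth vectors by scalars. Now let $\bG$ be a connected reductive group over a finite extension $F$ of $\QQ_p$, and let $V$ be an admissible $p$-adic Banach representation of $\bG(F)$. The enveloping algebra acts on the dense subspace $V^\la$ of locally $\QQ_p$-analytic vectors. This subspace can be reducible when $V$ is irreducible, so Schur's lemma does not apply to it directly. Dospinescu and Schraen \cite{DS13} proposed the following statement, which we take in the form of \cite[Conj 1.1]{Fu25}.

\begin{conj}\label{DS}
If $V$ is an absolutely irreducible admissible Banach representation of $\bG(F)$, then $V^\la$ has finite length and admits an infinitesimal character.
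\end{conj}

Fu \cite{Fu25} found a counterexample, of canonical dimension $2$, for the units of the quaternion algebra over $\QQ_p$ with $p\geq5$. The argument there depends on compactness modulo the center, and Fu asks in \cite[Conj 1.3]{Fu25} whether the conjecture survives for quasi-split groups. We determine all the groups for which it holds. There is no restriction on $p$ or $F$.

\begin{theorem}\label{main}
Conjecture \ref{DS} holds for $\bG(F)$ if and only if $\bG$ is a torus.

More precisely, suppose that $\bG$ is not a torus. Then, over some finite extension of $\QQ_p$, there is an absolutely irreducible admissible Banach representation $V$ of $\bG(F)$ with trivial central character such that no nonzero polynomial in the Casimir operator annihilates $V^\la$. The representation $V^\la$ has infinite length and no infinitesimal character. If $\bG$ is not quasi-split, $V$ can be chosen unitary.
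\end{theorem}

An absolutely irreducible admissible representation has a central character. Its canonical (Gelfand--Kirillov) dimension is therefore at most $[F:\QQ_p]\dim\bG^\ad$. For quasi-split groups of rank one this trivial bound is sharp.

\begin{theorem}\label{maximal}
If $\bG$ is quasi-split of semisimple $F$-rank one, the representation $V$ in Theorem \ref{main} can be chosen of canonical dimension $[F:\QQ_p]\dim\bG^\ad$. In particular, $\GL_2(F)$ has an absolutely irreducible admissible Banach representation of canonical dimension $3[F:\QQ_p]$.
\end{theorem}

Representations with an infinitesimal character are much smaller. Dospinescu--Pa\v{s}k\=unas--Schraen \cite{DPS23} bounded their dimension in general. For $\GL_2(F)$ and $p>2$, Sorgdrager \cite{Sor26} obtained the bound $[F:\QQ_p]$, Zhao \cite{Zha26} proved equality for infinite-dimensional representations, and Ding \cite{Din26} proved that $V^\la$ has finite length. By our theorems, irreducibility cannot replace the infinitesimal character in any of these results.

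Absolutely irreducible \emph{unitary} admissible representations of $\GL_2(\QQ_p)$ do have infinitesimal characters (\cite{Dos12}, \cite{CDP14}). So the last sentence of Theorem \ref{main} cannot hold for all groups. We do not settle the unitary version of the conjecture for the other quasi-split groups.

The main case of the construction is a quasi-split group $G$ of rank one. It acts on a tree and is an amalgam $K_1*_IK_2$. A representation of $G$ is obtained by identifying a free $\QQ_p[[K_1]]$-module with a free $\QQ_p[[K_2]]$-module over $\QQ_p[[I]]$. This method comes from the work of Pa\v{s}k\=unas \cite{Pas10} and Breuil--Pa\v{s}k\=unas \cite{BP12}. We use a non-integral identification. It is designed so that a multiple $\psi$ of a hyperbolic element preserves a lattice, on which it satisfies
\[ \psi\mu\equiv(\tau-1)\mu \pmod p,\qquad \psi\bar n^{-1}\mu\equiv p\mu \pmod{p^2}. \]
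Here $\mu$ is one of the generators, $\tau$ is a compact element of the torus, and $\bar n$ is unipotent.

We then prove that $\mu$ is either zero or non-torsion in every quotient. The first congruence and the noetherian property show that the annihilator of $\mu$, taken modulo $p$ and modulo $\psi$-nilpotent elements, is generated by measures on a Borel subgroup (Lem \ref{induced}). This ideal is proper (Lem \ref{proper}). The second congruence forces its elements to satisfy a vanishing condition at every sufficiently small scale, and no nonzero measure satisfies all these conditions (Lem \ref{separation}). This last step is a noncommutative variant of the separation of Frobenius scales in Chai's rigidity theorem \cite{Cha08}.

For anisotropic groups we follow Fu in inducing a generic character from a closed subgroup. We prove irreducibility differently, by Clifford theory modulo $p$, and the proof applies to every division algebra. The remaining groups are reached by parabolic induction. There we adapt the big cell arguments of Ban--Hundley \cite{BH16} and Abe--Herzig \cite{AH23}, and the Bruhat filtration modulo $p$ of Vign\'eras \cite{Vig08}.

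\section{Notation}\label{notation}
By restriction of scalars we assume $F=\QQ_p$. Representations have coefficients in $\QQ_p$ unless stated otherwise, and irreducible means topologically irreducible.

For a compact $p$-adic Lie group $U$, the rings $\FF_p[[U]]$, $\ZZ_p[[U]]$ and $\QQ_p[[U]]=\ZZ_p[[U]][1/p]$ are noetherian. Submodules of finitely generated modules over them are closed. We regard their elements as measures, and write $x|_O$ for the restriction of $x$ to a compact open set $O$.

If $U$ is uniform with basis $u_1,\dots,u_d$, then $\gr\FF_p[[U]]=\FF_p[b_1,\dots,b_d]$, where $b_j$ is the symbol of $u_j-1$ \cite{DDMS99}. For a finitely generated $\FF_p[[U]]$-module $X$, let $\Ch(X)$ be the support of $\gr X$ and put $\dim X=\dim\Ch(X)$. In a short exact sequence, $\Ch$ of the middle term is the union of the other two.

Let $G$ be a $p$-adic Lie group with reductive Lie algebra $\fg$. An \emph{Iwasawa $G$-module} is a $\QQ_p[G]$-module with compatible finitely generated $\QQ_p[[U]]$-module structures for the compact open subgroups $U$. By \cite{ST02}, the functor $V\mapsto M=V'$ is an anti-equivalence from admissible Banach representations to Iwasawa $G$-modules. By \cite[Thm 5.2, Thm 7.1]{ST03}, the distribution algebra $D(U,\QQ_p)$ is flat over $\QQ_p[[U]]$, and
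\begin{equation}\label{la dual}
(V^\la)'=D(U,\QQ_p)\otimes_{\QQ_p[[U]]}M.
\end{equation}
We also use \cite[Thm 1.1]{DS13}. It says that an irreducible admissible Banach or locally analytic representation has a finite-dimensional endomorphism algebra, reduced to the scalars in the absolutely irreducible case. It also says that such a representation becomes a direct sum of absolutely irreducible ones after a finite extension of scalars.

\begin{definition}
Let $\Delta$ be the Casimir operator of the Killing form of $[\fg,\fg]$. An admissible Banach representation $V$ is \emph{$\Delta$-faithful} if no nonzero polynomial in $\Delta$ annihilates $V^\la$.
\end{definition}

\begin{lem}\label{reductions}
Let $V$ be an irreducible $\Delta$-faithful representation of $G$.
\begin{enumerate}
\item If $G$ is open, normal and of finite index in $G_1$, then $G_1$ has an irreducible $\Delta$-faithful representation of the same canonical dimension.
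\item For some finite $E/\QQ_p$, the representation $V\otimes E$ has an absolutely irreducible $\Delta$-faithful summand $V_1$ of the same canonical dimension. Moreover $V_1^\la$ has infinite length.
\end{enumerate}
\end{lem}
\begin{proof}
For (1), take an irreducible subrepresentation of $\Ind_G^{G_1}V$. Its restriction to $G$ is a sum of conjugates of $V$, and conjugation fixes $\Delta$.

For (2), take any absolutely irreducible summand $V_1$. Over $\QQ_p$ it is a sum of copies of $V$, so it is $\Delta$-faithful and has the same dimension. The operator $\Delta$ is algebraic on every irreducible subquotient of $V_1^\la$. If $V_1^\la$ had finite length, a product of minimal polynomials would annihilate it.
\end{proof}

\section{A quasi-split group of rank one and a module glued along its tree}\label{gluing}
In this section and the next, $\bH$ is an adjoint quasi-split group of rank one over $\QQ_p$, that is, a restriction of scalars of $\mathrm{PGL}_2$ or $\mathrm{PU}_3$. Let $G\subset\bH(\QQ_p)$ be the image of the points of the simply connected cover. It is open, normal and of finite index. Its Lie algebra $\fg$ is simple over $\QQ_p$, and we put $d=\dim\fg$.

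We recall the structure of $G$ from \cite{Tit79}. Let $\epsilon$ be an edge of the Bruhat--Tits tree, $I$ its stabilizer, and $K_1,K_2$ the stabilizers of its endpoints. Then
\[ G=K_1*_IK_2,\qquad [K_i:I]=q_i+1\geq3. \]
Let $T$ be the centralizer of a maximal split torus whose apartment contains $\epsilon$. It is abelian. Let $s_i\in K_i$ normalize $T$ and act on the apartment as a reflection. Then $t=(s_2s_1)^{-1}$ lies in $T$, and $\epsilon,s_1^{-1}\epsilon,t\epsilon$ are consecutive edges.

Let $B=TN$ be the Borel subgroup fixing the end $\lim_{k\to\infty}t^k\epsilon$, and let $\oN$ be the opposite unipotent group. A subscript $0$ denotes intersection with $I$, so that $I=\oN_0B_0$. The automorphism $\theta(g)=t^{-1}gt$ fixes $T$ and contracts $N$. For $k\geq0$ we have
\[ I_k:=I\cap t^kIt^{-k}=\theta^{-k}(\oN_0)B_0. \]

The stabilizers of $s_1^{-1}\epsilon$ and $t\epsilon$ in $\oN_0$ have indices $q_1$ and $q_1q_2$. Regular unipotent elements are dense in $\oN_0$, so we can choose a regular $\bar n\in\oN_0$ which fixes $s_1^{-1}\epsilon$ and moves $t\epsilon$. Put
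\[ s_2'=s_2s_1\bar n^{-1}s_1^{-1}\in K_2,\qquad g_0=s_2's_1=t^{-1}\bar n^{-1}. \]
The elements $1,s_2,s_2'$ lie in distinct cosets in $I\backslash K_2$.

We next choose a finite bipartite graph, with multiple edges allowed, whose vertices of type $i$ have degree $q_i+1$. We require it to contain
\begin{itemize}
\item vertices $v_1,v_2$ of types $1,2$, joined by two edges $e_1,e_2$;
\item a connected subgraph $\mathcal Y$ of first Betti number $d+1$ which contains $v_1$ but not $v_2$.
\end{itemize}
To obtain one, take a ladder with $d+2$ rungs, attach $v_1$ to a corner of type $2$, and add $v_2,e_1,e_2$. All degrees are now at most $3$. Add isolated vertices until the numbers $n_i$ of vertices of each type satisfy $n_1(q_1+1)=n_2(q_2+1)$, and supply the missing edges arbitrarily. Let $e_3$ be a third edge at $v_2$.

At each vertex $v$ of type $i$, label the edges $e$ at $v$ by a system of representatives $k_{v,e}$ of $I\backslash K_i$, subject to
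\[ k_{v_1,e_1}=s_1,\quad k_{v_1,e_2}=1,\quad k_{v_2,e_1}=1,\quad k_{v_2,e_2}=s_2,\quad k_{v_2,e_3}=s_2'. \]
The holonomy of an edge $e$ traversed from $v$ to $v'$ is $k_{v',e}^{-1}k_{v,e}$. Holonomies are composed from right to left along paths. Choose a spanning tree of $\mathcal Y$. The remaining edges $f_0,\dots,f_d$ of $\mathcal Y$ define loops at $v_1$, with holonomies $\gamma_0,\dots,\gamma_d$.

Multiplying one label of $f_j$ on the left by elements of $I$ moves $\gamma_j$ through an open subset of $G$ and leaves the other $\gamma_i$ unchanged. Fix $0\neq Y\in\operatorname{Lie}T$. As $\fg$ is simple, the vectors $\Ad(\gamma)Y$ with $\gamma$ in any nonempty open set span $\fg$. We can therefore arrange that
\begin{equation}\label{basis}
\Ad(\gamma_1)Y,\dots,\Ad(\gamma_d)Y \text{ is a basis of } \fg.
\end{equation}
Put $\Sigma=\{\gamma_j,\gamma_0\gamma_j\mid1\leq j\leq d\}$.

Choose an open pro-$p$ subgroup $B'=N'T'$ of $B_0$ with $g_0B'g_0^{-1}\subset I$, where $T'\cong\ZZ_p^r$ and $N'=\theta^j(N_0)$ for some large $j$. Let $\tau\in T'$ be the exponential of a nonzero multiple of $Y$, so small that $\gamma\tau\gamma^{-1}\in I$ for all $\gamma\in\Sigma$. In $\QQ_p[G]$ set
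\[ \lambda=\tau-1,\qquad \psi=p^6t^{-1}. \]
The finite-dimensional continuous representations of $G$ are algebraic representations of the simply connected cover, so there are only countably many. Hence we can choose $\alpha\in\ZZ_p^\times$ such that
\begin{equation}\label{alpha}
p^2\alpha \text{ is not an eigenvalue of } (\psi-\lambda)\psi \text{ on any of them.}
\end{equation}
Define
\[ R=\begin{pmatrix}\lambda&p\alpha\\p&0\end{pmatrix},\qquad S=\begin{pmatrix}0&1\\1&0\end{pmatrix}. \]
The matrix $p^2R^{-1}$ has entries in $\ZZ_p[\tau]$.

Let $\cM_i$ be the free $\QQ_p[[K_i]]$-module with two generators for each vertex $v$ of type $i$, written as a column $\vm_v$. For an edge $e$ with endpoints $v,v'$ of types $1,2$, put $\va_e=k_{v,e}\vm_v$ and $\vb_e=k_{v',e}\vm_{v'}$. The entries of the $\va_e$ form a $\QQ_p[[I]]$-basis of $\cM_1$, and those of the $\vb_e$ form one of $\cM_2$. We identify $\cM_1$ and $\cM_2$ over $\QQ_p[[I]]$ by the invertible substitution
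\begin{equation}\label{glue}
\begin{gathered}
\vb_{e_1}=p^3\va_{e_1},\qquad \vb_{e_2}=p^{-3}R\va_{e_2},\qquad \vb_{e_3}=\va_{e_3}+p^{-2}\va_{e_2},\\
\vb_{f_0}=S\va_{f_0},\qquad \vb_e=\va_e \text{ for all other } e.
\end{gathered}
\end{equation}
Since $G=K_1*_IK_2$, the result is an Iwasawa $G$-module $\cM$. Write $\vm=\vm_{v_1}=\va_{e_2}$ and let $\mu,\mu'$ be its entries. From (\ref{glue}) we get $\vm_{v_2}=p^3s_1\vm$ and
\begin{equation}\label{exact}
\psi\vm=R\vm,\qquad \gamma_0\vm=S\vm,\qquad \gamma_j\vm=\vm\quad(1\leq j\leq d).
\end{equation}

\begin{prop}\label{lattice}
There is a finitely generated $\ZZ_p[[I]]$-submodule $\cL'\ni\mu'$ of $\cM$ such that $\cL=\ZZ_p[[I]]\mu+\cL'$ is a $\psi$-stable lattice with the following properties.
\begin{enumerate}
\item $\psi\cL'\subset p\cL$.
\item Modulo $p\cL$, we have $\psi u\mu\equiv\theta(u)\lambda\mu$ for $u\in I_1$, and $\psi u\mu\equiv0$ for $u\in I\smallsetminus I_1$.
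\item $\psi\bar n^{-1}\mu\equiv p\mu\pmod{p^2\cL}$.
\end{enumerate}
\end{prop}
\begin{proof}
All spans are over $\ZZ_p[[I]]$. Let $\cL_1$ be spanned by the entries of all the $\va_e$, and $\cL_2$ by those of all the $\vb_e$. Then $\cL_i$ is $K_i$-stable. Let $A$ be spanned by $\mu,\mu'$, let $C$ be spanned by the entries of the $\va_e$ with $e\neq e_1,e_2$, and let $J$ be spanned by $C$ and the entries of $\vm_{v_2}$. By (\ref{glue}),
\[ A\subset p\cL_2,\qquad C\subset p^{-1}\cL_2,\qquad J\subset\cL_1\subset p^{-3}\cL_2,\qquad \cL_2\subset p^{-3}A+J. \]
Set $\cL'=\ZZ_p[[I]]\mu'+pJ$, so that $\cL=A+pJ$. Since $\psi=p^6s_2s_1$, we have
\[ \psi(pJ)\subset p^7s_2\cL_1\subset p^4\cL_2\subset p\cL. \]

Let $u\in I$ and put $u'=s_1us_1^{-1}$. There are three cases.
\begin{itemize}
\item If $u\in I_1$, then $\psi u\vm=\theta(u)R\vm$.
\item If $u'\notin I$, then $s_1u\notin I\cup Is_1$, so $s_1u\vm$ has entries in $C$. Hence $\psi u\vm$ has entries in $p^5\cL_2\subset p\cL$.
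\item If $u'\in I$ and $u\notin I_1$, then $s_2u'\notin I\cup Is_2$. Hence $\psi u\vm=p^3s_2u'\vm_{v_2}$ is an $I$-translate of $p^3\vb_e$ for some $e\neq e_1,e_2$. Its entries lie in $pA+p^3C\subset p\cL$.
\end{itemize}
As $R\equiv\operatorname{diag}(\lambda,0)\pmod p$, this gives (2), and by continuity it gives (1) and $\psi\cL\subset\cL$. Finally
\[ \psi\bar n^{-1}\vm=p^3s_2'\vm_{v_2}=p\vm+p^3\va_{e_3}, \]
and $p^3C\subset p^2\cL$. This gives (3).
\end{proof}

\section{Some simple Iwasawa modules of maximal canonical dimension}\label{rank one}
We keep the notation of \S\ref{gluing}. Let $M$ be any quotient of the Iwasawa $G$-module $\cM$ in which $\mu\neq0$. Then $\mu'\neq0$ too, because $\psi\mu'=p\mu$. Let $M^\circ$ be the image of $\cL$, and put $\oM=M^\circ/pM^\circ$ and $\Omega=\FF_p[[I]]$. Induction on Prop \ref{lattice}(2) gives
\begin{equation}\label{psi power}
\psi^k(x\bar\mu)=\theta^k(x|_{I_k})\lambda^k\bar\mu\qquad(x\in\Omega,\ k\geq1).
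\end{equation}
The left ideals
\[ \fa_k=\{x\in\Omega\mid\psi^k(\Omega x\bar\mu)=0\} \]
increase with $k$. They are therefore equal to a fixed left ideal $\fa$ for all large $k$. Put $\fb=\fa\cap\FF_p[[B_0]]$.

Let $\pr:\Omega\to\FF_p[[B_0]]$ be the pushforward along $I=\oN_0B_0\to B_0$. If $u\in\oN_0$ runs over representatives of $I/I_k$, then every $x\in\Omega$ satisfies
\begin{equation}\label{limits}
\pr(x)=\lim_{k\to\infty}\sum_uu^{-1}\cdot x|_{uI_k},\qquad x=\lim_{k\to\infty}\sum_uu\cdot\pr(x|_{uI_k}).
\end{equation}

\begin{lem}\label{induced}
If $x\in\fa$, then $\pr(x|_{uI_k})\in\fb$ for all $u$ and $k$. In particular $\fa=\Omega\fb$.
\end{lem}
\begin{proof}
Let $u'\in I$. By (\ref{psi power}), the element $\psi^k(u'\cdot x|_{uI_k}\cdot\bar\mu)$ equals $\psi^k(u'x\bar\mu)$ if $u'u\in I_k$, and is zero otherwise. So $\fa_k$ is stable under restriction to the cosets $uI_k$. Since $\fa=\fa_k$ for all large $k$, the ideal $\fa$ is stable under all these restrictions at once. As $\fa$ is closed, the first formula in (\ref{limits}) gives $\pr(\fa)\subset\fb$. The second formula gives $\fa=\Omega\fb$.
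\end{proof}

\begin{lem}\label{proper}
The left ideal $\fa$ is proper.
\end{lem}
\begin{proof}
Suppose $\fa=\Omega$. By Prop \ref{lattice}(1), a power of $\psi$ then maps $M^\circ$ into $pM^\circ$. Since $\psi$ commutes with $\tau$, it follows that $R^k\vm=\psi^k\vm$ tends to $0$ in the $p$-adic topology. Every element of $G$ acts on $M$ as a bounded operator, so
\[ (\gamma R\gamma^{-1})^k\gamma\vm\longrightarrow0\qquad(\gamma\in\Sigma). \]
By (\ref{exact}) and the choice of $\tau$, these columns have entries in $X=\ZZ_p[[I]]\mu+\ZZ_p[[I]]\mu'$. The $p$-power torsion of $M^\circ/X$ is bounded, so the entries lie in $pX$ for large $k$. Taking the first entry, with $k$ a large power of $p$, we obtain
\[ (\gamma\tau^k\gamma^{-1}-1)\gamma\mu\in pX\qquad(\gamma\in\Sigma). \]
Now $\gamma_j\mu=\mu$ and $\gamma_0\gamma_j\mu=\mu'$ for $1\leq j\leq d$. By (\ref{basis}), the stabilizers in $I$ of the classes of $\mu$ and $\mu'$ in $X/pX$ have Lie algebra $\fg$, so they are open. Thus $X/pX$ is finite, and $X[1/p]$ is finite-dimensional.

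The sum of all finite-dimensional $I$-stable subspaces of $M$ is $G$-stable. It is finite-dimensional because $M$ is noetherian, and it contains $\mu'\neq0$. But (\ref{exact}) gives $(\psi-\lambda)\psi\mu'=p^2\alpha\mu'$, which contradicts (\ref{alpha}).
\end{proof}

The next lemma does not involve $M$. Put $o=g_0^{-1}B=\bar nB\in G/B$.

\begin{lem}\label{separation}
Let $0\neq x\in\FF_p[[B']]$. For all large $k$, the pushforward of $\theta^k(x)\lambda^k$ along $b\mapsto bo$ is a nonzero measure on $G/B$.
\end{lem}
\begin{proof}
Write elements of $B'$ as $ah$ with $a\in N'$ and $h\in T'$. For $\phi\in C^\infty(N',\FF_p)$, let $x_\phi\in\FF_p[[T']]$ be the pushforward to $T'$ of the measure $\phi(a)x$. Consider the functions all of whose right translates lie in the kernel of $\phi\mapsto x_\phi$. They form a proper subrepresentation of $C^\infty(N',\FF_p)$. Since $N'$ is pro-$p$, the quotient has a nonzero invariant vector. A lift $\phi$ of this vector satisfies
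\begin{equation}\label{leading}
y:=x_\phi\neq0,\qquad x_{\phi(\,\cdot\,c)}=y\quad\text{for all } c\in N'.
\end{equation}

The group $N$ acts simply transitively on $G/B\smallsetminus\{B\}$. Let $T_k\subset T'$ be the stabilizer of the compact open set $\theta^k(N')o$. Fix $h_1\in T'$. Define a locally constant function $f$ on $G/B$ by $f(\theta^k(a)h_1o)=\phi(a)$ for $a\in N'$, and by zero elsewhere. For $h\in h_1T_k$ write $ho=\theta^k(c(h))h_1o$, where $c(h)\in N'$ depends continuously on $h$. Then
\[ f(\theta^k(a)ho)=\begin{cases}\phi(ac(h))&\text{if } h\in h_1T_k,\\0&\text{otherwise.}\end{cases} \]
We have $\theta^k(x)\lambda^k=\theta^k(x\lambda^k)$, and $(x\lambda^k)_{\phi'}=x_{\phi'}\lambda^k$ for every $\phi'$. The translate $\phi(\,\cdot\,c(h))$ is locally constant in $h$. By (\ref{leading}), the integral of $b\mapsto f(bo)$ against $\theta^k(x)\lambda^k$ is therefore $(y\lambda^k)(h_1T_k)$. It remains to show that $y\lambda^k$ has nonzero image in $\FF_p[T'/T_k]$.

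Since $\bar n$ is regular and $\bH$ is adjoint, the centralizer of $\bar n$ in $T$ is trivial. Hence $h\mapsto ho$ is an injective immersion of the compact group $T'$, and so is bi-Lipschitz onto its image. The diameter of $\theta^k(N')o$ decreases exponentially in $k$. Thus there is $\eta>0$ such that, for large $k$, we have $T_k\subset(T')^{p^j}$ for some $j\geq\eta k$. Every element of the kernel of $\FF_p[[T']]\to\FF_p[T'/T_k]$ then has order at least $p^{\eta k}$ in the power series ring $\FF_p[[T']]$. The order of $y\lambda^k$ grows only linearly in $k$.
\end{proof}

\begin{prop}\label{no relation}
We have $\fb\cap\FF_p[[B']]=0$.
\end{prop}
\begin{proof}
By Lem \ref{proper}, there is a maximal left ideal $\fq\supset\fb$ of $\FF_p[[B_0]]$. Let $I^+=\oN_0B_0^+$ be the normal pro-$p$ Sylow subgroup of $I$. The normal pro-$p$ subgroup $B_0^+$ of $B_0$ acts trivially on simple $\FF_p[[B_0]]$-modules, so $\fq\cap\FF_p[[B_0^+]]$ is the augmentation ideal. This has two consequences.
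\begin{enumerate}
\item[(a)] $\lambda\in\fq$.
\item[(b)] If $x'\in\Omega\fq$ is supported on $I^+$, its pushforward to $G/B$ is zero.
\end{enumerate}
For (b), note that $x'\mapsto\pr(x'|_{uI_k})$ is right $\FF_p[[B_0]]$-linear. So $\pr(x'|_{uI_k})$ lies in $\fq\cap\FF_p[[B_0^+]]$, and $x'(uI_k)=0$ for all $u$ and $k$.

If $x'\bar\mu$ lies in the image of $\cL'$, then $x'\in\fa_1\subset\Omega\fq$ by Prop \ref{lattice}(1) and Lem \ref{induced}. Hence there is an $\Omega$-linear map
\[ \pi:\oM\to\Omega/\Omega\fq \]
which sends $\bar\mu$ to $1$ and kills the image of $\cL'$. Since $\psi\oM\subset\Omega\lambda\bar\mu$, (a) shows that $\pi$ kills $\psi\oM$.

Let $x\in\fb\cap\FF_p[[B']]$ and let $k$ be large. By (\ref{psi power}), the measure $x_k=\theta^k(x)\lambda^k\in\FF_p[[B']]$ kills $\bar\mu$. Choose a lift $\tilde x_k\in\ZZ_p[[B']]$ and write $\tilde x_k\mu=pw$ with $w\in M^\circ$. Apply $\psi\bar n^{-1}=p^6g_0$. Since $g_0B'g_0^{-1}\subset I$, Prop \ref{lattice}(3) gives
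\[ p\,\psi(\bar n^{-1}w)=(g_0\tilde x_kg_0^{-1})\,\psi\bar n^{-1}\mu\equiv p\,(g_0\tilde x_kg_0^{-1})\mu\pmod{p^2M^\circ}. \]
Divide by $p$ and apply $\pi$. We find $g_0x_kg_0^{-1}\in\Omega\fq$. This measure is supported on a pro-$p$ subgroup of $I$, hence on $I^+$. By (b), the pushforward of $x_k$ along $b\mapsto bg_0^{-1}B=bo$ is zero. This holds for all large $k$, so $x=0$ by Lem \ref{separation}.
\end{proof}

\begin{theorem}\label{full}
The group $G$ has an irreducible admissible Banach representation $V$ of canonical dimension $\dim G$ such that $U(\fg)$ acts faithfully on $V^\la$.
\end{theorem}
\begin{proof}
Let $M$ be the quotient of $\cM$ by an Iwasawa $G$-submodule which is maximal among those not containing $\mu$. Every nonzero Iwasawa $G$-submodule of $M$ contains $\mu$. So the one generated by $\mu$ is simple. Let $V$ be the corresponding Banach representation.

Let $U$ be a uniform open subgroup contained in the open set $\oN_0B'$. Suppose that $x\in\FF_p[[U]]$ kills $\bar\mu$. Then $x\in\fa$, and all the measures $\pr(x|_{uI_k})$ are supported on $B'$. They vanish by Lem \ref{induced} and Prop \ref{no relation}, so $x=0$ by (\ref{limits}).

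A nonzero annihilator of $\mu$ in $\QQ_p[[U]]$ could be scaled to be integral with nonzero reduction. Hence $\QQ_p[[U]]\mu\subset V'$ is free, and $V$ has canonical dimension $\dim G$. By flatness and (\ref{la dual}), $(V^\la)'$ contains a copy of $D(U,\QQ_p)$, on which $U(\fg)$ acts faithfully.
\end{proof}

\section{Some simple Iwasawa modules for anisotropic groups}\label{anisotropic}
Now let $\bH$ be adjoint, $\QQ_p$-simple and anisotropic, with Lie algebra $\fg$ of dimension $d$. Then $\bH(\QQ_p)$ is compact, $\fg$ is simple and has no nonzero nilpotent element, and all simple factors of $\fg$ over $\overline\QQ_p$ have type $A$ \cite{Tit79}. We note two consequences.

First, $\fg$ has no subalgebra of codimension one. Indeed, no operator $\ad Z$ has a nonzero eigenvalue in $\QQ_p$, since an eigenvector would be nilpotent. So such a subalgebra would act trivially on the quotient line and would be an ideal.

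Second, let $\fh$ be a maximal proper subalgebra containing a Cartan subalgebra. Its set of roots over $\overline\QQ_p$ is closed. It is also symmetric, because the roots whose negatives are missing give a space of nilpotent elements defined over $\QQ_p$. In type $A$ this means that $\fh$ is geometrically a proper Levi subalgebra. Hence $\fh\neq[\fh,\fh]$, and the Killing form is nondegenerate on $\fh^\perp\neq0$.

Fix a uniform open subgroup $U\subset\bH(\QQ_p)$ and put $H=\exp(\fh\cap\log U)$. Call a finitely generated module \emph{just infinite} if it is infinite and all its proper quotients are finite. Such a module has no nonzero finite submodule. By the noetherian property, every infinite finitely generated $\FF_p[[U]]$-module has a just infinite quotient.

\begin{lem}\label{clifford}
Let $U_0\subset U$ be open. Let $X$ be a just infinite $\FF_p[[U_0]]$-module with a nonzero vector $\xi$ fixed by some $1\neq h\in U_0$. Then there are a proper open subgroup $U_1\subset U_0$, a just infinite $\FF_p[[U_1]]$-module $X_1$ with the same property, and an embedding $X\hookrightarrow\Ind_{U_1}^{U_0}X_1$ with finite cokernel.
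\end{lem}
\begin{proof}
As $\fg$ is simple, the $\ZZ_p$-span of $\Ad(U_0)\log h$ is a lattice in $\fg$. It has a basis of the form $\Ad(u_j)\log h$, $1\leq j\leq d$. After replacing $h$ by a sufficiently large $p$-power of itself, the exponential of this lattice is a uniform normal subgroup $W$ of $U_0$, with basis $u_jhu_j^{-1}$.

Let $X/X'$ be a just infinite quotient of $X$ as a $W$-module. The intersection of the finitely many $U_0$-translates of $X'$ is $U_0$-stable of infinite index, so it is zero. Thus $X$ is semisimple of finite length in the Serre quotient of finitely generated $\FF_p[[W]]$-modules by finite ones, and $U_0$ permutes its isotypic components transitively.

Suppose there is only one component. Then every infinite $W$-submodule of $X$ has characteristic variety $\Ch(X)$, taken with respect to $W$. The submodule $\FF_p[[W]]u_j\xi$ is infinite, since otherwise it would generate a finite $U_0$-submodule. Its generator is fixed by $u_jhu_j^{-1}$, so its characteristic variety lies in $\{b_j=0\}$. As this holds for every $j$, we get $\Ch(X)=\{0\}$. This is impossible because $X$ is infinite.

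So there are several components. For each of them, take the corresponding quotient of $X$ without nonzero finite submodules. Then $X$ embeds with finite cokernel in the sum of these quotients. Let $X_1$ be one in which $\xi$ has nonzero image, and let $U_1\supset W$ be the stabilizer of its component. The sum is $\Ind_{U_1}^{U_0}X_1$, and the image of $\xi$ in $X_1$ is fixed by $h\in W$. The induction of a nonzero submodule of $X_1$ is infinite, so it meets $X$ and has finite index. Hence $X_1$ is just infinite.
\end{proof}

\begin{prop}\label{just infinite}
The $\FF_p[[U]]$-module $\FF_p[[U/H]]$ is just infinite.
\end{prop}
\begin{proof}
Let $X$ be a just infinite quotient, with its $H$-fixed generator $\xi$. The graded module of $\FF_p[[U/H]]$ is a polynomial ring in $\dim U/H$ variables, so every proper quotient has smaller dimension. It suffices to prove that $\dim X=\dim U/H$.

Iterating Lem \ref{clifford} gives open subgroups $U\supsetneq U_1\supsetneq U_2\supsetneq\cdots$ and inclusions of finite index
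\[ X\subset Y_1\subset Y_2\subset\cdots,\qquad Y_i=\Ind_{U_i}^UX_i. \]
The $Y_i$ have no nonzero finite submodules, so they are just infinite. The closed subgroup $H'=\bigcap_iU_i$ has infinite index. As $\fg$ has no subalgebra of codimension one, $\dim U/H'\geq2$.

We claim that $\dim X\geq2$. Let $\ell_n$ be the length of $X$ as an $\FF_p[[U^{p^n}]]$-module modulo finite modules. The Mackey decomposition of $Y_i$ for large $i$ gives
\[ \ell_n\geq[U:H'U^{p^n}]\geq c\,p^{2n} \]
with $c>0$ independent of $n$. If $\dim X=1$, there is a constant $e$ such that the part of $\gr X$ of degree less than $j$ has dimension at most $ej$. Each infinite $U^{p^n}$-subquotient of $X$ gives an infinite finitely generated graded module over $\FF_p[b_1^{p^n},\dots,b_d^{p^n}]$, which contributes at least $j/p^n-O(1)$ to this dimension. Hence $\ell_n\leq ep^n$ for all $n$, a contradiction.

Next we use Gabber's maximality argument. Put $s=d-\dim X\leq d-2$ and $\mathrm E^j=\operatorname{Ext}^j_{\FF_p[[U]]}(-,\FF_p[[U]])$. The ring $\FF_p[[U]]$ is Auslander regular. In particular, $\mathrm E^j$ vanishes on finite modules for $j<d$, and every finitely generated module $Y$ of dimension $d-s$ has a natural map $Y\to\mathrm E^s\mathrm E^sY$ whose kernel has smaller dimension (see \cite{Bjo89}, \cite[\S3]{Ven02}). It follows that $\mathrm E^sY_i=\mathrm E^sX$, and that the $Y_i$ embed compatibly in the noetherian module $\mathrm E^s\mathrm E^sX$. So $Y_i$ is a fixed module $Y$ for large $i$.

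The space of coinvariants $Y_U=(X_i)_{U_i}$ is nonzero by Nakayama's lemma. A nonzero linear form on it gives compatible surjections $Y\to\FF_p[U/U_i]$, hence a surjection $Y\to\FF_p[[U/H']]$. This is an isomorphism because $Y$ is just infinite.

Thus $\xi$ is a nonzero $H$-invariant $\FF_p$-valued measure on $U/H'$. Choose a compact open set $O$ with $\xi(O)\neq0$, and an open subgroup $H_1\subset H$ preserving $O$. If $H_1$ had no fixed point on $U/H'$, all its orbits on $U/U_i$ would have cardinality divisible by $p$ for large $i$. This would force $\xi(O)=0$. So a conjugate of $H_1$ lies in $H'$. Maximality of $\fh$ now gives $\dim H'=\dim H$, and $\dim X=\dim U/H$.
\end{proof}

The finite-dimensional $\fg$-modules have only countably many weights, and $\fh\neq[\fh,\fh]$. So there is a continuous character $\chi:H\to1+p\ZZ_p$ whose derivative has no eigenvector in any finite-dimensional $\fg$-module.

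\begin{theorem}\label{compact}
For such a character $\chi$, the representation
\[ V_\chi=\{f\in C(U,\QQ_p)\mid f(uh)=\chi(h)f(u)\text{ for } u\in U,\ h\in H\} \]
of $U$ is irreducible, admissible and $\Delta$-faithful. Every open subgroup of $\bH(\QQ_p)$ has a representation with these three properties.
\end{theorem}
\begin{proof}
The dual of $V_\chi$ is $X[1/p]$, where $X=\ZZ_p[[U]]\otimes_{\ZZ_p[[H]]}\chi$ and $X/pX=\FF_p[[U/H]]$. A proper $p$-torsion-free quotient of $X$ reduces to a proper quotient of $X/pX$. By Prop \ref{just infinite} it has finite $\ZZ_p$-rank, so it is zero by the choice of $\chi$. Hence $X[1/p]$ is simple.

The space $V_\chi^\la$ consists of the locally analytic sections of a line bundle on $U/H$. On it $\Delta$ is a differential operator of order two, whose principal symbol at the base point is the Killing form on $\fh^\perp$. This form is nonzero, so $V_\chi$ is $\Delta$-faithful. For the last assertion, choose $U$ normal in the given open subgroup and apply Lem \ref{reductions}(1).
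\end{proof}

\section{Construction of the representations}\label{construction}
Let $\bG$ be a connected reductive group over $\QQ_p$ which is not a torus, and put $G=\bG(\QQ_p)$. Let $P=LN$ be minimal among the parabolic subgroups whose Levi factor is not a torus.

If $\bG$ is quasi-split, the adjoint group $\bH$ of $L$ is as in \S\ref{gluing}. Otherwise $P$ is a minimal parabolic subgroup, and we let $\bH$ be a simple factor of the adjoint group of $L$; it is as in \S\ref{anisotropic}. The image of $L$ in $\bH(\QQ_p)$ contains the image of the simply connected cover. By Thm \ref{full} and Lem \ref{reductions}(1), or by Thm \ref{compact}, this image has an irreducible admissible $\Delta$-faithful representation $\sigma$. We inflate $\sigma$ to $P$.

Let $\mathfrak l,\mathfrak n$ be the Lie algebras of $L,N$, and let $\delta:P\to\QQ_p^\times$ be the determinant of the adjoint action on $\mathfrak n$. In the quasi-split case, the Cartan decomposition provides an integer $m\geq1$ and a constant $c$ such that
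\begin{equation}\label{growth}
\|\sigma(l)\|\leq c\,\|\Ad_{\mathfrak l}(l)\|^{m-1}\qquad(l\in L).
\end{equation}
In the other case $\sigma$ factors through a compact group, and we put $m=0$. Define
\[ \Pi=\{f\in C(G,\sigma)\mid f(gb)=\delta(b)^{-m}\sigma(b)^{-1}f(g)\text{ for } g\in G,\ b\in P\}, \]
with $G$ acting by left translation. Its norm is the supremum over a compact set $\mathcal K$ with $G=\mathcal KP$. It is an admissible Banach representation with trivial central character, and it is unitary if $\bG$ is not quasi-split.

Let $\oN$ be the opposite unipotent group. We identify compactly supported functions $\oN\to\sigma$ with elements of $\Pi$ supported in $\oN P$. Choose $z$ in the split center of $L$ whose eigenvalues on $\mathfrak n$ have absolute value greater than $1$. Choose a compact open subgroup $\oN_0\subset\oN$ with $z\oN_0z^{-1}\subset\oN_0$. The operator $\Phi=\delta(z)^{-m}z$ satisfies
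\[ (\Phi f)(u)=f(z^{-1}uz)\qquad(u\in\oN). \]
We say that $f\in\Pi$ \emph{concentrates} if $\Phi^nf\to0$ uniformly on $\mathcal K\smallsetminus\oN_0P$.

\begin{lem}\label{bounded}
The operators $\Phi^n$, $n\geq0$, are uniformly bounded. If $\bG$ is quasi-split, every $f\in\Pi$ concentrates.
\end{lem}
\begin{proof}
In the unitary case there is nothing to prove, so let $\bG$ be quasi-split. For $k\in\mathcal K$ write $z^{-n}k=k'b$ with $k'\in\mathcal K$ and $b\in P$. Let $l$ be the image of $b$ in $L$, and put $\rho=|\delta(z^nb)|^{-1}$. Then
\[ \|(\Phi^nf)(k)\|\leq\rho^m\,\|\sigma(l^{-1})\|\,\|f\|. \]

Let $\omega$ span $\bigwedge^{\dim\mathfrak n}\mathfrak n$. The operators $Z_n=\delta(z)^{-n}z^n$ on the exterior algebra of $\fg$ are uniformly bounded. In degree $\dim\mathfrak n$ they converge to a projection onto $\QQ_p\omega$. From $z^nk'=kb^{-1}$ we get, for $X\in\mathfrak l$,
\[ Z_nk'\omega=\delta(z^nb)^{-1}k\omega,\qquad Z_nk'(\omega\wedge X)=\delta(z^nb)^{-1}k(\omega\wedge\Ad(l^{-1})X). \]
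Hence $\rho$ and $\rho\|\Ad_{\mathfrak l}(l^{-1})\|$ are bounded independently of $n$ and $k$. By (\ref{growth}), $\|(\Phi^nf)(k)\|\leq c'\rho\|f\|$ for a constant $c'$. This proves the first assertion.

The first identity also shows that $\rho\cdot\operatorname{dist}(k\omega,\QQ_p\omega)\to0$ uniformly in $k$. The stabilizer of the line $\QQ_p\omega$ is $P$, so this distance is bounded below on the compact set $\mathcal K\smallsetminus\oN_0P$. Thus $\rho\to0$ uniformly there.
\end{proof}

\begin{lem}\label{generation}
Suppose that a closed subrepresentation $V\subset\Pi$ contains a function $f$ which concentrates and has $f(1)\neq0$. Then $V=\Pi$.
\end{lem}
\begin{proof}
Let $\mathcal A$ be the $\ZZ_p$-algebra spanned by the operators $u\Phi^n$ with $u\in\oN_0$ and $n\geq0$. It is uniformly bounded on $\Pi$ by Lem \ref{bounded}. It also acts on $C^\infty(\oN_0,\ZZ_p)$, compatibly with its action on $C^\infty(\oN_0,\ZZ_p)\otimes\sigma\subset\Pi$.

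The $\oN_0$-invariants of $C^\infty(\oN_0,\FF_p)$ are the constants. They lie in every nonzero submodule, and they generate the whole space over $\mathcal A$. So this $\mathcal A$-module is simple with endomorphism ring $\FF_p$. Let $W\subset C^\infty(\oN_0,\ZZ_p)$ be a direct summand of finite rank and let $j\geq1$. By the Jacobson density theorem and successive approximation modulo powers of $p$, there is $a\in\mathcal A$ with
\[ a\phi\equiv\phi(1)\mathbf 1_{\oN_0}\pmod{p^j}\qquad\text{for all }\phi\in W. \]

Since $f$ concentrates, $\Phi^nf$ is arbitrarily close to an element of $W\otimes\sigma$ for suitable $n$ and $W$. Also $(\Phi^nf)(1)=f(1)$. Applying the operators $a$, we conclude that $\mathbf 1_{\oN_0}\otimes f(1)\in V$.

The subspace $\{v\in\sigma\mid C_c^\infty(\oN,\QQ_p)\otimes v\subset V\}$ is therefore nonzero. It is closed and $L$-stable, so it equals $\sigma$. Thus $V$ contains $C(\oN_0,\sigma)$, whose translates span $\Pi$.
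\end{proof}

\begin{prop}\label{quotient}
The representation $\Pi$ has an irreducible quotient. If $\bG$ is quasi-split, $\Pi$ is itself irreducible.
\end{prop}
\begin{proof}
A nonzero subrepresentation contains a function which is nonzero at $1$. So the quasi-split case follows from Lem \ref{bounded} and Lem \ref{generation}.

Assume that $\bG$ is not quasi-split. Let $\sigma^\circ$ be an $L$-stable unit ball of $\sigma$, and $\Pi^\circ$ the corresponding unit ball of $\Pi$. We consider smooth representations of $\oN\rtimes z^\ZZ$. For $w$ in the relative Weyl group, put $S_w=C_c^\infty(\oN wP/P,\FF_p)$.

The group $\oN_w=\oN\cap w\oN w^{-1}$ acts simply transitively on $\oN wP/P$. The module $S_w$ is simple even over $\oN_w\rtimes z^\ZZ$. Indeed, a nonzero submodule contains a function supported in a compact open subgroup of $\oN_w$, hence the characteristic function of that subgroup, and this generates $S_w$. For $w\neq1$, the module $S_1$ is not simple over $\oN_w\rtimes z^\ZZ$, since restriction of functions to $\oN_w\subsetneq\oN$ gives a proper nonzero quotient. Hence $S_w\not\cong S_1$ for $w\neq1$.

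Because $P$ is minimal, $w^{-1}zw$ and $w^{-1}\oN w\cap P$ act trivially on $\sigma$. Put $C_j=C_c^\infty(\oN,\sigma^\circ/p^j)\subset\Pi^\circ/p^j$. Every simple subquotient of $C_j$ is $S_1$. By the Bruhat filtration, $S_1$ is not a subquotient of $(\Pi^\circ/p^j)/C_j$.

Let $V\subset\Pi$ be a closed subrepresentation. Put $V_j=(V\cap\Pi^\circ)/p^j$ and $W_j=V_j\cap C_j$. The cokernel of $W_{j+1}\to W_j$ is a subquotient both of $C_j$ and of $V_{j+1}/W_{j+1}$, so it is zero. If $W_1\neq0$, we thus obtain a nonzero $f\in V$ whose reduction lies in $C_j$ for every $j$. An $\oN$-translate of $f$ concentrates and is nonzero at $1$, so $V=\Pi$ by Lem \ref{generation}.

Hence $V$ is proper if and only if $V_1\cap C_1=0$. This condition passes to the closure of the union of a chain. By Zorn's lemma, $\Pi$ has a maximal proper closed subrepresentation.
\end{proof}

\begin{prop}\label{faithful}
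Every nonzero quotient $\Pi/V$ by a closed subrepresentation is $\Delta$-faithful.
\end{prop}
\begin{proof}
Modulo $\mathfrak nU(\fg)$, the operator $\Delta$ is an element of the center of $U(\mathfrak l)$. This element acts on $\sigma^\la\otimes\delta^m$ as $a\Delta_\bH+b$, where $\Delta_\bH$ is the Casimir operator of $\bH$ and $a,b\in\QQ_p$ with $a\neq0$. Indeed, the center of $\mathfrak l$ acts by scalars, its other simple factors act trivially, and the Killing form of $\fg$ restricts to a nonzero multiple of that of $\bH$.

Let $Q$ be a nonzero polynomial. Choose $v\in\sigma^\la$ with $Q(a\Delta_\bH+b)v\neq0$. The vector $f=\mathbf 1_{\oN_0}\otimes v$ is locally analytic. The function $Q(\Delta)f$ is supported in $\oN_0P$, and its value at $1$ is $Q(a\Delta_\bH+b)v$. By Lem \ref{generation}, it does not belong to $V$. So $Q(\Delta)$ does not annihilate $(\Pi/V)^\la$.
\end{proof}

\begin{proof}[Proof of Theorems \ref{main} and \ref{maximal}]
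If $\bG$ is a torus, Schur's lemma shows that every absolutely irreducible admissible representation is a continuous character. Such a character is locally analytic, so Conjecture \ref{DS} holds.

Otherwise, Prop \ref{quotient} and Prop \ref{faithful} give an irreducible admissible $\Delta$-faithful representation of $G$ with trivial central character. It is unitary if $\bG$ is not quasi-split. By Lem \ref{reductions}(2), after a finite extension of scalars it has an absolutely irreducible $\Delta$-faithful summand $V$, and $V^\la$ has infinite length. Since $\Delta$ is not a scalar on $V^\la$, there is no infinitesimal character. This proves Theorem \ref{main}.

If $\bG$ is quasi-split of semisimple rank one, then $P=G$, $\bH=\bG^\ad$ and $\Pi=\sigma$. By Thm \ref{full} and Lem \ref{reductions}, $V$ has canonical dimension $\dim\bG^\ad$. This proves Theorem \ref{maximal}.
\end{proof}

\end{document}
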